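# Logarithmic deviation of ergodic averages for billiards in irrational polygons

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

Introduction
1. The double of a polygon and its angular modes
2. Commutator formulas
3. Regularization across the flow
4. The logarithmic upper bound
5. The Teichmüller disk of the unfolding
6. The number of directions, the failure of the power law, and open questions

## Introduction

The ergodic theorem identifies the limit of a time average, but it does not say how long one must wait to see it. For area-preserving flows on surfaces of higher genus the answer is a power law. It was discovered by Zorich [20] and established by Forni [8]: for almost every such flow and a typical smooth function $f$ of zero average,
$$\limsup_{T\to\infty}\frac{\log\big|\int_0^T f(\phi_s p)\,ds\big|}{\log T}=\lambda_2,\qquad 0<\lambda_2<1, \tag{0.1}$$
for almost every $p$. Here $\lambda_2$ is the second Lyapunov exponent of the Kontsevich–Zorich cocycle.

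One of the mechanical systems behind this theory is the billiard in a polygon. If the polygon is rational, the directional flows can be renormalized by the Teichmüller flow. Almost all of them are uniquely ergodic [12], and Athreya and Forni [3] proved a bound $O(T^{1-\alpha})$ for their deviation. If an angle is an irrational multiple of $\pi$, this renormalization is no longer available.

For a long time ergodicity [12], [17] and weak mixing [5] were known only for irrational polygons extremely well approximated by rational ones. Forni and Moll [9] then studied the cohomological equation on flat surfaces with Diophantine holonomy. A recent preprint of OpenAI [14] proves that every triangle with an irrational angle is weakly mixing. These results give no speed of convergence, and we know of no earlier rate for a polygon with a Diophantine angle.

Numerical experiments point in two directions. Generic triangles appear to mix at a polynomial rate [4]. In irrational *right* triangles, which model two elastic point masses on a segment, a trajectory acquires new directions extremely slowly [2], [18]. The effect is so strong that Wang, Casati and Prosen [18] took it as evidence of non-ergodicity.

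We prove a logarithmic bound on the deviation for almost every polygon. We also prove that no power law can replace it in general: it fails in every irrational right triangle.

A *polygon* $P$ is a compact connected planar region bounded by finitely many disjoint simple polygonal curves. Let $\phi_s$ be the billiard flow on $P\times S^1$, with coordinates $(x,\theta)$ and normalized Lebesgue measure $\mu$. Put
$$A^\lambda_Tf=\frac1T\int_0^Te^{-i\lambda s}f\circ\phi_s\,ds,\qquad A_T=A_T^0,$$
$$\|f\|_{\rm Lip}=\|f\|_\infty+\|\nabla_xf\|_\infty+\|\partial_\theta f\|_\infty .$$
Constants $C,c>0$ depend only on $P$ unless stated otherwise.

**Theorem 0.1.** *Suppose that $P$ has an angle $\pi\vartheta$ such that*
$$\sum_{n\ge1}\frac1{n^2\,\operatorname{dist}(n\vartheta,\mathbb Z)}<\infty. \tag{0.2}$$
*Let $f$ have zero average and $\|f\|_{\rm Lip}\le1$, and let $T\ge3$.*

(i) *We have $\|A_Tf\|_{1}\le C(\log T)^{-1/5}$. For almost every $p$, as $T\to\infty$,*
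$$\int_0^Tf(\phi_sp)\,ds=O\Big(T\,\frac{(\log\log T)^2}{(\log T)^{1/5}}\Big).$$

(ii) *We have $\|A_T^\lambda f\|_1\le C(\log T)^{-1/13}$ for all $\lambda\in\mathbb R$. For every $g\in L^2$,*
$$\frac1T\int_0^T|\langle f\circ\phi_s,g\rangle|^2\,ds\le C\,\|g\|_2^2\,(\log T)^{-1/13}.$$

Condition (0.2) holds if $\operatorname{dist}(n\vartheta,\mathbb Z)\ge cn^{-\tau}$ with $\tau<2$. Thus it holds for almost every $\vartheta$ and, by Roth's theorem, for every algebraic irrational $\vartheta$. Only one angle is constrained. Theorem 4.1 gives an explicit rate for every irrational $\vartheta$.

Call $P$ *almost right-angled* if it is simply connected and all its angles but two are integer multiples of $\pi/2$. Examples are right triangles, right trapezoids, and staircases closed by one slanted side. Call such a polygon *irrational* if the two remaining angles are irrational multiples of $\pi$. Let $K_T(p)$ be the number of distinct directions, modulo $\pi$, taken by the trajectory of $p$ up to time $T$.

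**Theorem 0.2.** *Let $P$ be an irrational almost right-angled polygon. For all large $T$ and all integers $1\le m\le\sqrt T$,*
$$\mu\{K_T>m\}\le C\,\frac{(\log T)^3\log\log T}{m},\qquad \mu\{K_T\le m\}\le C\Big(\frac{m^2}{\log T}\Big)^{1/5}. \tag{0.3}$$
*Hence, for every $\epsilon>0$, almost every trajectory satisfies*
$$(\log T)^{1/2-\epsilon}\le K_T\le(\log T)^{3+\epsilon}\quad\text{for all large }T.$$

No Diophantine condition is needed here. The theorem accounts for the experiments: two masses on a segment do explore their whole energy shell, but they need a stretched exponential time to take $m$ different velocities.

**Theorem 0.3.** *Let $P$ be an irrational almost right-angled polygon.*

(i) *For all large $T$,*
$$\sup\Big\{\|A_Tf\|_1:\ \int f\,d\mu=0,\ \|f\|_{\rm Lip}\le1\Big\}\ \ge\ \frac{c}{(\log T)^3\log\log T}.$$

(ii) *There is a $C^\infty$ function $f$ of zero average, vanishing near the sides of the table, such that for almost every $p$*
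$$\limsup_{T\to\infty}\frac{\log\big|\int_0^Tf(\phi_sp)\,ds\big|}{\log T}=1 .$$

For almost every right triangle, the worst-case speed of convergence on Lipschitz functions therefore lies between two negative powers of $\log T$. The two exponents do not match. We do not determine the true speed for a generic polygon, which may well be polynomial.

The proof of Theorem 0.1 uses the angular Fourier decomposition of Guillemin and Kazhdan [10] and the commutator formula of Pestov and Uhlmann [15]. This extends Forni's use of Cauchy–Riemann operators in [7], [8]. Angular modes are also the basis of [9] and, as we understand it, of [14]. We claim no novelty for the strategy of applying an energy identity to a transverse smoothing of an invariant function.

The rate comes from two further steps. First, we bound the energy by the *mixed* derivative along and across the flow. Second, the norm of this derivative is invariant under the Teichmüller scaling, and the errors made at different scales are almost orthogonal. Averaging over $\log T$ scales then gains a power of $\log T$.

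The upper bound in Theorem 0.2 has a different origin. The unfolding of an almost right-angled polygon, taken modulo $\pm1$, has genus zero, so its Teichmüller disk is a holomorphic motion of the sphere. A classical area inequality produces a positive harmonic function that controls this motion. The use of harmonicity is in the spirit of Herman [11] and of [8, §3]. The result is a finite-time, infinite-genus counterpart of the theorem that $\lambda_2\to1$ in hyperelliptic strata of growing genus, due to Yu [19] and Eskin, Kontsevich, Möller and Zorich [6]. We do not use that theorem.

## 1. The double of a polygon and its angular modes

Let $M$ be the double of $P$. It is a closed oriented flat surface with two faces, and an angle $\pi\vartheta$ of $P$ becomes a cone angle $2\pi\vartheta$. Let $\Sigma\subset M$ be the set of vertices. Let $SM$ be the unit tangent bundle of $M\setminus\Sigma$, with its probability Liouville measure $\mu$. The billiard is a factor of the geodesic flow, which we also denote by $\phi_s$, and we lift functions on $P\times S^1$ to $SM$. We write $\|\cdot\|$ for the $L^2$ norm.

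In an oriented flat chart put
$$X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .$$
These vector fields are globally defined and commute. They generate measure-preserving flows $\phi_s$ and $\psi_s$, defined almost everywhere.

For $f$ on $SM$ let $\|f\|_*=\|f\|_\infty+\|\nabla_xf\|_\infty$, with the gradient taken inside the two faces. The segments of length $|s|$ which meet the boundary of a face have measure $O(|s|)$. Therefore
$$\|f\circ\psi_s-f\|_1\le C|s|\,\|f\|_* . \tag{1.1}$$

We also need the following bound, for $0<\epsilon\le L$:
$$\mu\{p:\ \operatorname{dist}(\phi_sp,\Sigma)\le\epsilon\text{ for some }|s|\le L\}\le C\epsilon L. \tag{1.2}$$
Indeed, during $[-2L,2L]$ such an orbit spends time at least $\epsilon$ in the $2\epsilon$-neighbourhood of $\Sigma$. That neighbourhood has measure $O(\epsilon^2)$.

Let $\Pi_n$ be the orthogonal projection onto the functions which are locally of the form $g(x)e^{in\theta}$, and write $u_n=\Pi_nu$. The operators $\eta_\pm=\frac12(X\mp iY)$ commute, map mode $n$ to mode $n\pm1$, and satisfy $\eta_\pm^*=-\eta_\mp$. Hence, for $u\in C_c^\infty(SM)$,
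$$e_n:=\|\eta_+u_n\|^2=\|\eta_-u_n\|^2=\tfrac14\|\nabla u_n\|^2 . \tag{1.3}$$

Let $\mathcal U$ be the space of functions $u\in L^2(SM)$ which vanish near the fibres over $\Sigma$ and satisfy $Xu,Yu,XYu\in L^2$. The space $C_c^\infty(SM)$ is dense in $\mathcal U$ for the corresponding graph norm. To see this, use a partition of unity and mollify first in $x$, then in $\theta$. It therefore suffices to prove Lemmas 1.1 and 2.1 for smooth $u$.

Fix an angle $\pi\vartheta$ of $P$ with $\vartheta$ irrational. Put $\kappa_n=\operatorname{dist}(n\vartheta,\mathbb Z)$ for $n\ne0$, and $\kappa_0=1$.

**Lemma 1.1.** *For $u\in\mathcal U$ we have $\|u_0-\int u\,d\mu\|^2\le Ce_0$, and $\|u_n\|^2\le C\kappa_n^{-1}e_n$ for $n\neq0$.*

*Proof.* The first bound is the Poincaré inequality on $M$, which is bi-Lipschitz equivalent to a smooth closed surface.

For the second, use polar coordinates $(\rho,\varphi)$, $\rho\le\rho_1$, at the chosen cone point, and write $u_n=ge^{in\theta}$. One turn around the point multiplies $g$ by $e^{\pm2\pi in\vartheta}$. Put $G(\rho)^2=\int|g|^2d\varphi$. Expanding in $\varphi$ gives $\int|\partial_\varphi g|^2d\varphi\ge(\kappa_n/\vartheta)^2G^2$. Since $G$ vanishes near $0$,
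$$Ce_n\ \ge\ \int_0^{\rho_1}\Big(G'^2+\frac{\kappa_n^2G^2}{\vartheta^2\rho^2}\Big)\rho\,d\rho\ \ge\ \frac{2\kappa_n}{\vartheta}\int_0^{\rho_1}GG'\,d\rho=\frac{\kappa_n}{\vartheta}\,G(\rho_1)^2 .$$
The function $|g|$ is well defined on $M$, and $|\nabla|g||\le|\nabla g|$. The Poincaré inequality with a trace term gives $\|u_n\|^2\le C\big(e_n+G(\rho_1)^2\big)$, and the bound follows. ∎

## 2. Commutator formulas

Write $X_\lambda=X-i\lambda$. The next lemma controls each angular mode of $u$ without any bound on $Yu$.

**Lemma 2.1.** *Let $u\in\mathcal U$ with $\|u\|\le1$, and put $w=X_\lambda u$. Suppose that $\|w\|\le\varepsilon$ and $\|Yw\|\le\varepsilon$, where $0<\varepsilon\le1$. Then, for every $k\in\mathbb Z$:*

1. *if $\lambda=0$, then $e_k\le C\varepsilon$;*
2. *for every real $\lambda$, we have $e_k+\lambda^2\|u_k\|^2\le C(1+\lambda^2)\,\varepsilon^{1/3}$.*

*Proof.* Let $Z=\eta_+-\eta_-=-iY$. This operator is symmetric, commutes with $X$, and satisfies $Z^2=X^2-4\eta_+\eta_-$. Put
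$$m_k=\lambda^2\|u_k\|^2,\qquad y_k=\|(Zu)_k\|^2,\qquad \varepsilon'=(1+|\lambda|)\,\varepsilon .$$
Let $H=\sum_n\operatorname{sgn}(n-k)\,\Pi_n$, with $\operatorname{sgn}0=0$. Evaluating on each mode gives $[H,\eta_\pm]=\pm(\eta_\pm\Pi_k+\Pi_k\eta_\pm)$. Hence
$$[H,X]=Z\Pi_k+\Pi_kZ,\qquad [H,Z]=X\Pi_k+\Pi_kX. \tag{2.1}$$

We compute $\langle[H,X]u,Zu\rangle$ in two ways. We have $[H,X]u=Hw-X_\lambda Hu$, and $X_\lambda$ is skew-symmetric. The second formula in (2.1) then gives
$$\langle[H,X]u,Zu\rangle=2\operatorname{Re}\langle Zw,Hu\rangle+\langle w,\,Xu_k+(Xu)_k\rangle .$$
On the other hand, $X^2u=-\lambda^2u+i\lambda w+Xw$. The first formula in (2.1) gives
$$\langle[H,X]u,Zu\rangle=y_k+\langle u_k,Z^2u\rangle=y_k+4e_k-m_k+\langle u_k,i\lambda w\rangle-\langle Xu_k,w\rangle .$$
Since $\|Xu_k\|^2=2e_k$ and $\|(Xu)_k\|\le|\lambda|+\varepsilon$, we obtain
$$|4e_k+y_k-m_k|\le C\varepsilon'+2\varepsilon\sqrt{2e_k}. \tag{2.2}$$
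In particular
$$e_k\le m_k+C\varepsilon', \tag{2.3}$$
which proves (1).

By (2.3), the right side of (2.2) is $O(\varepsilon')$. Apply the parallelogram identity to $\eta_+u_{k-1}$ and $\eta_-u_{k+1}$. Their sum is $(Xu)_k=i\lambda u_k+w_k$ and their difference is $(Zu)_k$. Thus
$$m_k+y_k=2e_{k-1}+2e_{k+1}+O(\varepsilon').$$
Combining this with (2.2) yields
$$y_k=e_{k-1}-2e_k+e_{k+1}+O(\varepsilon'),\qquad m_k=e_{k-1}+2e_k+e_{k+1}+O(\varepsilon'). \tag{2.4}$$

Since $y_k\ge0$, the sequence $(e_k)$ is convex up to an error $O(\varepsilon')$. It follows that
$$2e_k\le e_{k-j}+e_{k+j}+Cj^2\varepsilon'\qquad(j\ge1).$$
Average over $1\le j\le N$, and use (2.3) and $\sum_n m_n\le\lambda^2$. We get $e_k\le\lambda^2/N+CN^2\varepsilon'$. The choice $N=\lceil\varepsilon^{-1/3}\rceil$ gives the bound for $e_k$ in (2). The second formula in (2.4) gives the bound for $m_k$. ∎

## 3. Regularization across the flow

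A time average is almost invariant, but it has no transverse regularity. We replace it by a function to which Lemma 2.1 applies.

**Lemma 3.1.** *Let $T\ge16$, $J=\lfloor\frac12\log_2T\rfloor$ and $J^{-1/2}\le r\le1$. Suppose that $|a|\le1$ and $|X_\lambda a|\le2/T$. Then there is $u\in\mathcal U$ with $|u|\le1$ such that*
$$\|X_\lambda u\|+\|YX_\lambda u\|\le\frac{C}{r\sqrt J} \tag{3.1}$$
*and*
$$|\langle u-a,f\rangle|\le Cr^2\|f\|_*\quad\text{for all }f. \tag{3.2}$$
*The constant does not depend on $\lambda$.*

*Proof.* **One scale.** Fix $J<j\le2J$, and put $\epsilon=2^{-j}$ and $L=r^2/\epsilon$. Then $1/T\le\epsilon\le L$. For $b=1,2,3,4$, let $G_b$ be the set of $p$ for which
$$(s,s')\longmapsto\psi_{s'}\phi_sp,\qquad |s|\le bL,\quad |s'|\le b\epsilon,$$
defines an isometric immersion of the closed rectangle into $M\setminus\Sigma$. These sets are open. By (1.2), $\mu(SM\setminus G_4)\le Cr^2$.

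Choose a smooth probability density $\beta$ supported in $(-1,1)$. On $G_1$ define
$$\chi(p)=\iint 1_{G_3}(\psi_{\epsilon s'}\phi_{Ls}p)\,\beta(s)\beta(s')\,ds\,ds',$$
and put $\chi=0$ elsewhere. Inclusions of rectangles show that $\chi=1$ on $G_4$ and $\chi=0$ outside $G_2$. Thus $\chi$ is smooth in the directions $X$ and $Y$, and
$$|X^{b_1}Y^{b_2}\chi|\le C L^{-b_1}\epsilon^{-b_2}\qquad(b_1\le1,\ b_2\le2).$$
Moreover, $\chi$ vanishes within distance $\epsilon$ of $\Sigma$, and its derivatives vanish on $G_4$.

Let $Sg=\int g\circ\psi_{\epsilon s'}\,\beta(s')\,ds'$. On $G_1$, the operator $S$ commutes with $X$ and satisfies $|Y^bSg|\le C\epsilon^{-b}\|g\|_\infty$ for $b\le2$. Put $u^{(j)}=\chi\,Sa$. Then $u^{(j)}\in\mathcal U$, and
$$w^{(j)}:=X_\lambda u^{(j)}=(X\chi)\,Sa+\chi\,S(X_\lambda a).$$
The first term is supported on a set of measure $O(r^2)$. Therefore, for $b=0,1,2$,
$$\|Y^bw^{(j)}\|\le C\epsilon^{-b}\Big(\frac rL+\frac1T\Big)\le\frac{C\,2^{(b-1)j}}{r}. \tag{3.3}$$
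By (1.1) and the inequality $\epsilon\le r^2$,
$$|\langle u^{(j)}-a,f\rangle|\le\|\chi-1\|_1\|f\|_\infty+\|S^*f-f\|_1\le Cr^2\|f\|_* . \tag{3.4}$$

**Averaging over the scales.** Let $u=J^{-1}\sum_{J<j\le2J}u^{(j)}$. Then (3.4) gives (3.2), and (3.3) gives $\|X_\lambda u\|\le C2^{-J}/r$. For $i\le j$, integration by parts and (3.3) give
$$|\langle Yw^{(i)},Yw^{(j)}\rangle|=|\langle Y^2w^{(i)},w^{(j)}\rangle|\le Cr^{-2}\,2^{i-j}.$$
Summing over $i$ and $j$, we obtain $\|YX_\lambda u\|^2\le C/(r^2J)$. This proves (3.1). ∎

## 4. The logarithmic upper bound

**Theorem 4.1.** *Let $P$ have an angle $\pi\vartheta$ with $\vartheta$ irrational. Let $f$ be a function on $SM$ with zero average and $\|f\|_*\le1$. For $N\ge1$ put*
$$\Lambda=1+\sum_{|n|\le N}\kappa_n^{-1/2}\|f_n\|,\qquad E=\Big\|\sum_{|n|>N}f_n\Big\| .$$
*Then, for all $T\ge3$ and $\lambda\in\mathbb R$,*
$$\|A_Tf\|_1\le C\Big(\frac{\Lambda^4}{\log T}\Big)^{1/5}+E,\qquad \|A_T^\lambda f\|_1\le C\Big(\frac{\Lambda^{12}}{\log T}\Big)^{1/13}+E. \tag{4.1}$$

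*Proof.* We may assume that $T$ is large. Choose $g$ with $|g|\le1$ and $\|A_T^\lambda f\|_1=\langle g,A_T^\lambda f\rangle$. Put
$$a=(A_T^\lambda)^*g=\frac1T\int_0^Te^{i\lambda s}g\circ\phi_{-s}\,ds .$$
Then $|a|\le1$ and $|X_\lambda a|\le2/T$. Let $u$ be given by Lemma 3.1, and put $\varepsilon=C/(r\sqrt J)$. The values of $r$ chosen below are at least $J^{-1/10}$, so $\varepsilon\le1$. By (3.2),
$$\|A_T^\lambda f\|_1\le Cr^2+\sum_{|n|\le N}|\langle u_n,f_n\rangle|+E. \tag{4.2}$$

Suppose first that $\lambda=0$. Lemma 2.1(1) and Lemma 1.1 give $|\langle u_n,f_n\rangle|\le C\kappa_n^{-1/2}\varepsilon^{1/2}\|f_n\|$. For $n=0$ this uses the zero average of $f$. The right side of (4.2) is then at most
$$Cr^2+C\Lambda\,(r\sqrt J)^{-1/2}+E.$$
Taking $r=(\Lambda^2/\sqrt J)^{1/5}$ gives the first bound.

For general $\lambda$, Lemma 2.1(2) gives $|\langle u_n,f_n\rangle|\le C\kappa_n^{-1/2}\varepsilon^{1/6}\|f_n\|$. For $|\lambda|\ge1$ this is immediate, and for $|\lambda|\le1$ it follows through Lemma 1.1. Taking $r=(\Lambda^6/\sqrt J)^{1/13}$ gives the second bound.

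In both cases the estimate is trivial if the chosen $r$ exceeds $1$. ∎

If $\|f\|_{\rm Lip}\le1$, then $\sum n^2\|f_n\|^2\le1$. By the Cauchy–Schwarz inequality,
$$E\le\frac1N,\qquad \Lambda^2\le C\Big(1+\sum_{n=1}^N\frac1{n^2\kappa_n}\Big). \tag{4.3}$$
Letting $T\to\infty$ and then $N\to\infty$ shows that the flow is ergodic whenever $\vartheta$ is irrational. For triangles this qualitative fact is contained in [14]. If $\kappa_n\ge c|n|^{-\tau}$ for some finite $\tau$, optimizing in $N$ gives a negative power of $\log T$.

*Proof of Theorem 0.1.* Under (0.2), the quantity $\Lambda$ is bounded independently of $N$. Letting $N\to\infty$ in (4.1) proves both $L^1$ estimates.

For the pointwise estimate, put $T_j=\exp(2^j)$. If $T\ge T_{j+1}=T_j^2$, then $|A_Tf-A_TA_{T_j}f|\le2/T_j$. By the maximal ergodic theorem,
$$\mu\Big\{\sup_{T>0}|A_TA_{T_j}f|>j^2\,2^{-j/5}\Big\}\le\frac{C}{j^2}.$$
The Borel–Cantelli lemma completes the proof of (i).

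For the correlations, let $\sigma$ be the spectral measure of $f$. For every $\lambda$,
$$\sigma\big([\lambda-\tfrac1T,\lambda+\tfrac1T]\big)\le2\|A_T^\lambda f\|^2\le2\|A_T^\lambda f\|_1\le C(\log T)^{-1/13}. \tag{4.4}$$
Write $\langle f\circ\phi_s,g\rangle=\int e^{is\xi}h(\xi)\,d\sigma(\xi)$, where $\|h\|_{L^2(\sigma)}\le\|g\|$. Majorizing the indicator of $[0,T]$ by a Gaussian gives
$$\frac1T\int_0^T|\langle f\circ\phi_s,g\rangle|^2ds\le C\iint|h(\xi)|\,|h(\xi')|\,e^{-T^2(\xi-\xi')^2}d\sigma(\xi)\,d\sigma(\xi').$$
The inequality $2|h(\xi)||h(\xi')|\le|h(\xi)|^2+|h(\xi')|^2$ and (4.4) finish the proof. ∎

## 5. The Teichmüller disk of the unfolding

From now on $P$ is irrational and almost right-angled. Let $A,B$ be its exceptional vertices, with angles $\alpha_A=\pi\vartheta$ and $\alpha_B$.

### 5.1. The unfolding

Let $y$ be a conformal map of $P$ onto the upper half-plane with $y(A)=0$ and $y(B)=\infty$. By reflection it identifies $M$ with the Riemann sphere.

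Let $\partial_0$ and $\partial_1$ be the boundary arcs sent to $\mathbb R_+$ and $\mathbb R_-$. Rotate $P$ so that the sides in $\partial_0$ are horizontal or vertical. The sides in $\partial_1$ then have direction $\alpha=\pm\pi\vartheta$ modulo $\pi/2$.

The coordinate $w=\log y$ identifies the universal cover $\widetilde M$ of $M\setminus\{A,B\}$ with $\mathbb C$. Each strip
$$P_n=\{n\pi\le\operatorname{Im}w\le(n+1)\pi\}$$
is a copy of the table. The surface $\widetilde M$ is simply connected and all its cone angles are multiples of $\pi$. Its flat metric therefore comes from a global meromorphic quadratic differential $q$. Locally $q=d\zeta^2$, where $\zeta$ is a flat coordinate. The value $q(v)$ on the unit tangent vector is constant along every geodesic.

Lift a billiard trajectory to a geodesic starting in $P_0$, and let $N_s$ be the index of the copy it occupies at time $s$. The law of reflection gives
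$$2\theta_s\equiv(-1)^{N_s}\big(2\theta_0-4\lceil N_s/2\rceil\,\alpha\big)\pmod{2\pi}. \tag{5.1}$$
For all but countably many $\theta_0$, different values of $N_s$ give different directions. Thus, almost everywhere,
$$K_T=\max_{s\le T}N_s-\min_{s\le T}N_s+1. \tag{5.2}$$

Let $F_k$ be the function on $SM$ equal to $e^{2ik\theta}$ on the front face and to $e^{-2ik\theta}$ on the back face, where $\theta$ is the billiard direction. It lies in the mode $2k$, it has $\|F_k\|_*=1$, and its real part is $\cos2k\theta$. By (5.1) and (5.2),
$$|F_k\circ\phi_s-F_k|\le2\pi\,\kappa_{2k}\,K_T\qquad(0\le s\le T). \tag{5.3}$$

### 5.2. A holomorphic motion

Fix a large $T$ and an integer $m\ge10$, and put
$$t=\log T,\qquad \rho_0=T^{-2},\qquad R=1-\tfrac12T^{-4}.$$
Let $M_m$ be the $m$-fold cyclic cover of $M$ branched at $A$ and $B$. It is a sphere with conformal coordinate $e^{w/m}$, obtained by gluing the two sides of the strip $\Omega=\{|\operatorname{Im}w|<\pi m\}$.

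Let $U_A,U_B\subset M_m$ be the flat disks of radius $\rho_0$ about $A$ and $B$, and put $\Omega_0=\Omega\setminus\overline{U_A\cup U_B}$.

The differential $q$ is in general discontinuous across the seam. We modify the Beltrami differential $\bar q/|q|$ slightly, so that the deformed structures have explicit coordinates at $A$ and $B$.

In $U_A$ write $q=d\zeta^2$ with $\zeta=\rho e^{i\varphi}$. The angle $\varphi$ runs over an interval $I$ of length $2m\alpha_A$, whose ends correspond to the seam. Let $I'\subset I$ be the longest initial subinterval whose length is a multiple of $\pi$. Make the same choices at $B$. Let $\nu$ equal $\bar q/|q|$ on $\Omega$, except on the two sectors of $U_A$ and $U_B$ lying over $I\setminus I'$, where $\nu=0$.

For $|z|<R$ put
$$G_z(\varphi)=\log(1+ze^{-2i\varphi})\qquad(\varphi\in I').$$
This function takes the same value at both ends of $I'$, and we extend it to $I$ by that constant. Define
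$$\xi^A_z=\exp\Big(\frac{\pi}{m\alpha_A}\Big(\log\frac\rho{\rho_0}+i\varphi+G_z(\varphi)\Big)\Big). \tag{5.4}$$
Over $I'$ this is a constant multiple of a power of $\zeta+z\bar\zeta$. Over $I\setminus I'$ it is conformal. The function $\varphi+\operatorname{Im}G_z$ is strictly increasing.

It follows that $\xi_z^A$ is a quasiconformal embedding of $U_A$ with Beltrami differential $z\nu$. Since $\operatorname{Re}G_z\ge\log(1-R)$, its image contains the disk $\{|\xi|<e^{-\epsilon}\}$, where
$$\epsilon=C_0\,t/m$$
for a constant $C_0$. Define $\xi_z^B$ in the same way, with the same $\epsilon$.

By the theorem of Ahlfors and Bers [1], there are quasiconformal homeomorphisms $x_z:M_m\to\widehat{\mathbb C}$ with Beltrami differential $z\nu$, such that $x_z(A)=0$, $x_z(B)=\infty$, and $x_z(p)$ is holomorphic in $z$ for each $p\ne B$.

The map $x_z\circ(\xi^A_z)^{-1}$ is univalent. By the Koebe distortion theorem, its derivative at $0$ is the limit of $x_z(p)/\xi^A_z(p)$ as $p\to A$, locally uniformly in $z$. This derivative is therefore holomorphic and nonvanishing in $z$. Dividing $x_z$ by it, we arrange that
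$$\lim_{p\to A}\frac{x_z(p)}{\xi^A_z(p)}=1.$$
By the same argument, the function
$$b(z)=\lim_{p\to B}\frac{1}{x_z(p)\,\xi_z^B(p)}$$
is holomorphic and nonvanishing.

At $z=0$, the map $x_0$ is a constant multiple of $e^{w/m}$. Near $A$ we have $|y|\sim c_A\rho^{\pi/\alpha_A}$, and near $B$ we have $|y|^{-1}\sim c_B\rho^{\pi/\alpha_B}$. Hence
$$\big|\log|b(0)|\big|\le Ct/m. \tag{5.5}$$

### 5.3. An area inequality

The next lemma is a classical case of the area principle for non-overlapping domains [13]. We include its proof.

**Lemma 5.1.** *Let $f,g$ be univalent on the unit disk $\mathbb D$, with $f(0)=g(0)=0$. Suppose that $f(\mathbb D)$ and $1/g(\mathbb D)$ are disjoint. Write*
$$\log\frac{f(\xi)}\xi=\sum_{n\ge0}a_n\xi^n,\qquad \log\frac{g(\xi)}\xi=\sum_{n\ge0}b_n\xi^n .$$
*Then*
$$\sum_{n\ge1}n\,(|a_n|^2+|b_n|^2)\le-2\log|f'(0)g'(0)| .$$

*Proof.* For $s<1$, consider the annulus between the images of $\{|\xi|=s\}$ under $f$ and $1/g$. Compute its area in the metric $|dx|/|x|$ by integrating $\log|x|\,d\arg x$ over the boundary. The result is
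$$-2\pi\big(2\log s+\operatorname{Re}(a_0+b_0)\big)-\pi\sum_{n\ge1}n\,(|a_n|^2+|b_n|^2)\,s^{2n}.$$
This number is nonnegative. Let $s\to1$. ∎

**Lemma 5.2.** *The function $\delta(z)=2\epsilon-\log|b(z)|$ is harmonic and nonnegative on $\{|z|<R\}$, and $\delta(0)\le Ct/m$. For every $p\in\Omega_0$ and every $0<\eta\le\frac12$,*
$$\big|\log|x_z(p)|\big|\le\epsilon+\delta(z)+\eta+\sqrt{2\,\delta(z)\log(1/\eta)} . \tag{5.6}$$

*Proof.* Harmonicity is clear, and the bound on $\delta(0)$ follows from (5.5). Apply Lemma 5.1 to
$$f(\xi)=x_z\circ(\xi_z^A)^{-1}(e^{-\epsilon}\xi),\qquad g(\xi)=\frac1{x_z\circ(\xi_z^B)^{-1}(e^{-\epsilon}\xi)} .$$
The hypothesis holds because $U_A$ and $U_B$ are disjoint. We have $\log|f'(0)|=-\epsilon$ and $\log|g'(0)|=\epsilon-\delta(z)$. Hence $\delta(z)\ge0$ and $\sum n(|a_n|^2+|b_n|^2)\le2\delta(z)$.

Put $s=e^{-\eta}$, so that $1-s^2\ge\eta$. By the Cauchy–Schwarz inequality,
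$$\sum_{n\ge1}|a_n|s^n\le\sqrt{2\,\delta(z)\log(1/\eta)} .$$
Thus $f(\{|\xi|\le s\})$ contains the disk
$$\log|x|\le-\eta-\epsilon-\sqrt{2\,\delta(z)\log(1/\eta)} .$$
The point $x_z(p)$ is not in $f(\mathbb D)$, which gives the lower bound in (5.6). The same argument with $g$ gives the upper bound. ∎

Lemma 5.2 confines the whole of $\Omega_0$ to a thin annulus. Holomorphic dependence on $z$ now prevents its points from travelling far around that annulus.

For $p\in\Omega_0$, choose $\log x_0(p)=w(p)/m+\text{const}$, and continue this branch in $z$. Put $r=1-T^{-4}$.

**Proposition 5.3.** *There is a set of $\omega\in S^1$, whose complement has measure at most $Ct^3\log t/m$, with the following property. For $z=-r\omega$ and all $p\in\Omega_0$,*
$$\big|\log|x_z(p)|\big|\le1,\qquad |\log x_z(p)-\log x_0(p)|\le\tfrac1{10}. \tag{5.7}$$

*Proof.* Put $\eta=c_0/(t^2\log t)$, where $c_0$ is a small constant. If $\epsilon>\eta$ there is nothing to prove, so assume $\epsilon\le\eta$.

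A nonnegative harmonic function on a disk is the Poisson integral of a positive measure. Its radial maximal function therefore satisfies the weak $L^1$ inequality. Hence, outside a set of $\omega$ of measure at most $C\delta(0)/\eta\le Ct^3\log t/m$, we have $\delta\le\eta$ on the entire radius in the direction $-\omega$.

Let $z'$ be a point of such a radius. By Harnack's inequality, $\delta\le3\eta$ on the disk centred at $z'$ of radius $\frac12(R-|z'|)$. On this disk, (5.6) gives
$$\big|\log|x_z(p)|\big|\le\gamma:=C\sqrt{\eta\log(1/\eta)}\qquad\text{for all }p\in\Omega_0 .$$
The derivative of a holomorphic function is controlled by its real part, so
$$\Big|\frac{d}{dz}\log x_z(p)\Big|_{z=z'}\le\frac{C\gamma}{R-|z'|}.$$
Integrating along the radius up to $|z|=r$ gives $|\log x_z(p)-\log x_0(p)|\le C\gamma t$. For $c_0$ small enough, this is at most $\frac1{10}$ and $\gamma\le1$. ∎

## 6. The number of directions, the failure of the power law, and open questions

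### 6.1. The number of directions

*Proof of Theorem 0.2.* **Upper bound.** We may assume $m\ge10$. For a unit tangent vector $v$ put $\omega=q(v)$. This quantity is preserved by the geodesic flow of $\widetilde M$, and it is uniformly distributed when the initial condition is chosen in $P_0\times S^1$.

Fix $\omega$ in the set given by Proposition 5.3. Put $z=-r\omega$ and $h_\omega=\operatorname{Im}\log x_z$ on $\Omega_0$.

Rotate a flat coordinate so that the direction $v$ is the first axis, and write it as $s+is'$. Then $\log x_z$ is locally a holomorphic function of
$$(1-r)s+i(1+r)s'.$$
It is injective on $\Omega_0$, and by (5.7) its image lies in a rectangle of bounded area. The Dirichlet integral of $h_\omega$ in the deformed coordinates equals the area of that image. Returning to the flat coordinates, we obtain
$$\int_{\Omega_0}|\partial_sh_\omega|^2\,dA\le C\,\frac{1-r}{1+r}\le CT^{-4}.$$
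The flat area of $\Omega_0$ is $O(m)$. Hence
$$\int_{\Omega_0}|\partial_sh_\omega|\,dA\le C\sqrt m\,T^{-2}. \tag{6.1}$$

By (1.2), the trajectories that come within $\rho_0$ of a vertex before time $T$ have measure at most $C/T$. Discard them.

Consider a remaining trajectory with $K_T>m$. By (5.2), it enters a copy $P_n$ with $|n|\ge m/2$ before time $T$. Up to the first such entrance it stays in $\Omega_0$. By (5.7), the variation of $h_\omega$ along this part of the trajectory is at least
$$\frac\pi2-\frac\pi m-\frac15\ \ge\ 1 .$$

The geodesic flow of $\widetilde M$ preserves Liouville measure. By (6.1), the integral of this variation over all initial conditions with admissible $\omega$ is at most $CT\cdot\sqrt m\,T^{-2}$. Markov's inequality now gives
$$\mu\{K_T>m\}\le C\,\frac{t^3\log t}m+\frac CT+\frac{C\sqrt m}T .$$
For $m\le\sqrt T$, this is the first inequality of (0.3).

**Lower bound.** Since $\vartheta$ is irrational, there is $k\ge1$ with
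$$\frac1{40m}\le\kappa_{2k}\le\frac1{20m}.$$
By (5.3), $|A_TF_k|\ge\frac12$ on the set $\{K_T\le m\}$. Apply Theorem 4.1 to $F_k$ with $N=2k$. Then $E=0$ and $\Lambda\le C\sqrt m$, so
$$\mu\{K_T\le m\}\le2\|A_TF_k\|_1\le C\Big(\frac{m^2}{\log T}\Big)^{1/5}.$$

**Almost everywhere bounds.** Apply (0.3) and the Borel–Cantelli lemma at the times $T_j=\exp(2^j)$, with $m=8^jj^3$ and with $m=\lceil2^{j(1-\epsilon)/2}\rceil$. Then use the monotonicity of $K_T$ in $T$. ∎

### 6.2. The failure of the power law

*Proof of Theorem 0.3.* (i) By (0.3), we can choose $m\le C(\log T)^3\log\log T$ such that $\mu\{K_T>m\}\le\frac1{10}$. By Dirichlet's theorem there is $1\le k\le100m$ with $\kappa_{2k}\le1/(100m)$.

Put $f=\cos2k\theta$. By (5.3),
$$\|A_Tf-f\|_1\le\frac{2\pi}{100}+\frac2{10}.$$
Since $\|f\|_1=2/\pi$, we get $\|A_Tf\|_1\ge\frac13$. The function $f$ has zero average and $\|f\|_{\rm Lip}\le Cm$, which proves (i).

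(ii) Choose a smooth function $\varrho(x)\ge0$ of average $1$, compactly supported in the interior of $P$. Let $\zeta_1,\zeta_2,\dots$ be independent and uniformly distributed in $[-1,1]$. Put
$$f(x,\theta)=\varrho(x)\sum_{k\ge1}\zeta_k\,k^{-\log k}\cos2k\theta .$$
This function is smooth and has zero average.

Let $T_j=\exp(2^j)$ and $m_j=8^jj^3$. By Dirichlet's theorem choose $k_j\le j^3m_j$ with $\kappa_{2k_j}\le1/(j^3m_j)$. For almost every $p=(x,\theta_0)$ and all large $j$,
$$K_{T_j}(p)\le m_j,\qquad |\cos2k_j\theta_0|\ge j^{-2},\qquad A_{T_j}\varrho(p)\ge\tfrac34 .$$
The first two statements follow from the Borel–Cantelli lemma. The third follows from the ergodicity obtained in Section 4. By (5.3), for all large $j$,
$$|A_{T_j}(\varrho\cos2k_j\theta)(p)|\ge\big(j^{-2}-2\pi j^{-3}\big)\,A_{T_j}\varrho(p)\ge\tfrac12\,j^{-2}.$$

Fix such a point $p$, and condition on all the coefficients except $\zeta_{k_j}$. The probability that
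$$|A_{T_j}f(p)|\le\tfrac12\,j^{-4}\,k_j^{-\log k_j}$$
is at most $j^{-2}$. Since $\log k_j=O(j)$, almost surely
$$|A_{T_j}f(p)|\ge e^{-Cj^2}=T_j^{-o(1)}\qquad\text{for all large }j .$$
By Fubini's theorem, almost every choice of the coefficients gives a function with the required property. ∎

### 6.3. Open questions

**Question 6.1.** For a typical right triangle, does $\log K_T/\log\log T$ converge? By Theorem 0.2 its limit points lie in $[\frac12,3]$. The experiments suggest a value near $1$.

**Question 6.2.** Does a power law hold for almost every triangle? By Theorem 0.3, a proof cannot rest on a Diophantine condition for a single angle. It must use a feature that right triangles lack, such as the positive genus of the unfolding modulo $\pm1$.

**Question 6.3.** Are irrational right triangles mixing? Theorem 0.3 rules out a polynomial rate of decay of correlations for smooth functions, but it does not rule out decay.
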